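\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\Tr}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
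\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfe}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\rf}{\mathrm r}
\newcommand{\dO}{\partial\Omega}
\allowdisplaybreaks[2]
\title[An exponential $H$-theorem in bounded domains]{Exponential Trend to Equilibrium for Large Solutions of the Boltzmann Equation in Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an exponential $H$-theorem for large solutions of the cutoff
Boltzmann equation with hard potentials in an arbitrary bounded Lipschitz
domain. The wall may be specular, diffuse, or any Maxwell combination of
the two. The only hypothesis that is uniform in time is an upper bound on
the collision frequency, which holds whenever the mass and energy
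densities are bounded. No regularity, lower bound, uniform pointwise
bound, or smallness is assumed. The main step is a finite-time estimate
of the Hellinger distance to equilibrium by the entropy produced in the
gas and at the wall. It makes no use of the billiard flow.
Finally, we treat walls with slightly varying temperature, for which the
entropy is not monotone. Under the same hypothesis, solutions of any size
converge exponentially to the non-equilibrium steady state of Esposito,
Guo, Kim, and Marra, provided the variation is small in terms of the
bounds on the collision frequency and the initial entropy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the relaxation of a gas enclosed in a container.
Let $\Omega\subset\R^3$ be bounded, open, and connected, with Lipschitz
boundary and outward normal $n$. The distribution $F\ge0$ solves
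\begin{equation}\label{eq:BE}
 \Tr F:=\partial_tF+v\cdot\nabla_xF=Q(F,F)
 \quad\text{in }(0,\infty)\times\Omega\times\R^3 .
\end{equation}
Here $Q(f,g)=Q^+(f,g)-\nu_gf$, where
\[
 Q^+(f,g)=\int_{\R^3\times\Sph^2}Bf'g_*'\,d\sigma dv_*,\qquad
 \nu_g=\int_{\R^3\times\Sph^2}Bg_*\,d\sigma dv_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. The kernel is a
cutoff hard potential:
\begin{equation}\label{eq:kernel}
 B=|v-v_*|^\gamma\,b\Bigl(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Bigr),\qquad
 0<\gamma\le1,\qquad 0<b_0\le b\le b_1 .
\end{equation}
Hard spheres correspond to $\gamma=1$ and constant $b$.

At a point of $\dO$ we write
\[
 f^\rf(v)=f\bigl(v-2(v\cdot n)n\bigr),\qquad
 J_f=\int_+f:=\int_{v\cdot n>0}f(v)\,(v\cdot n)\,dv .
\]
The wall Maxwellian $W_\theta=(2\pi\theta^2)^{-1}e^{-|v|^2/(2\theta)}$
satisfies $\int_+W_\theta=1$. We impose Maxwell's boundary condition
\begin{equation}\label{eq:BC}
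 F^\rf=(1-\alpha(x))F+\alpha(x)J_FW_{\theta(x)},\qquad
 x\in\dO,\quad v\cdot n(x)>0 .
\end{equation}
The accommodation coefficient $\alpha:\dO\to[0,1]$ and the wall
temperature $\theta:\dO\to[\frac12,2]$ are merely measurable. Specular
reflection is $\alpha\equiv0$, and diffuse reflection is $\alpha\equiv1$.

Set $\Phi(r\mid s)=r\log(r/s)-r+s$. The relative entropy and the local
entropy production are
\begin{gather*}
 H(f\mid g)=\iint_{\Omega\times\R^3}\Phi(f\mid g)\,dvdx,\\
 D_v(f)=\frac14\int_{\R^3\times\R^3\times\Sph^2}
 B\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma dv_*dv .
\end{gather*}
Both $\Phi$ and $(\sqrt r-\sqrt s)^2$ are convex and homogeneous of
degree one in $(r,s)$, and
\begin{equation}\label{eq:elementary}
 (\sqrt r-\sqrt s)^2\le\Phi(r\mid s)\le\frac{(r-s)^2}{s},\qquad
 4(\sqrt r-\sqrt s)^2\le(r-s)\log\frac rs .
\end{equation}
We write $\av v=(1+|v|^2)^{1/2}$, $B_R=\{|v|<R\}$, and
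$\cP=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$.

\medskip

When the wall is isothermal, the $H$-theorem predicts convergence to a
Maxwellian. For large solutions in a bounded domain, compactness proofs
were given by Desvillettes \cite{D90} for reflecting walls and by Arkeryd
and Nouri \cite{AN97} for diffuse walls. They provide no rate. The
quantitative theory is due to Desvillettes and Villani \cite{DV05}, who
obtained decay faster than any power of $t$. They assume a lower bound
on $F$ and uniform bounds on all its moments and derivatives, and they
handle specular reflection through a Korn inequality \cite{DV02}.
Villani \cite{V09} extended this theory to isothermal diffuse walls.

In the presence of a wall, the smoothness hypothesis cannot be expected
to hold for cutoff kernels. Kim \cite{Kim11} showed that nonconvex
boundaries create discontinuities. Guo, Kim, Tonon, and Trescases
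\cite{GKTT17} showed that second derivatives may fail to exist up to a
strictly convex boundary. The theory that does apply to rough solutions
is perturbative. It begins with Guo's $L^2$--$L^\infty$ method
\cite{Guo10}, extended to Maxwell's condition by Briant and Guo
\cite{BG16}. The results of Duan and Wang \cite{DW19} and of Duan, Ko, and
Lee \cite{DKL23} allow large amplitudes, but need a small $L^2$ norm or a
small relative entropy. For linear equations in smooth domains, every
accommodation coefficient is covered by Bernou, Carrapatoso, Mischler,
and Tristani \cite{BCMT23}.

Two recent papers remove the smoothness hypothesis on the torus. He,
Jiang, Kim, Lee, and Park \cite{HJJLP26} assume a uniform weighted
$L^1_vL^\infty_x$ bound. They obtain exponential convergence with a
nonconstructive prefactor. Lee \cite{Lee26} assumes a Gaussian lower
bound and a polynomially weighted $L^\infty$ upper bound. He proves a
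constructive finite-time estimate by applying a Fourier observability
inequality to $\log F$ on a velocity ball. This gives algebraic decay,
which the large-amplitude theory then improves to exponential decay. Both
papers name physical boundaries as a motivation, and both treat only the
periodic problem.

If the wall temperature is not constant, the expected limit is not a
Maxwellian, and the entropy is not a Lyapunov functional. For small
temperature variations, Esposito, Guo, Kim, and Marra \cite{EGKM13}
constructed a steady state and proved that it is locally stable. See
Duan, Huang, Wang, and Zhang \cite{DHWZ19} for soft potentials and a
class of large-amplitude perturbations, and Medina \cite{Med26} for
Maxwell's condition. These results concern data that are close to the
steady state in some norm.

We prove exponential relaxation of large solutions in both situations,
assuming that
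\begin{equation}\label{eq:intro-bound}
 \sup_{t,x}\int_{\R^3}\av v^\gamma F(t,x,v)\,dv<\infty .
\end{equation}
This says exactly that $\nu_F\le C\av v^\gamma$. It follows from upper
bounds on the mass and energy densities, and hence from the uniform
bounds assumed in \cite{DV05,HJJLP26,Lee26}. To our knowledge, no rate of
convergence was previously known in a three-dimensional container without
either smallness or uniform smoothness.

\medskip

From \cite{Lee26} we take the idea of applying a linear transport
estimate to the logarithm of $F$ on a velocity ball, and then
identifying the limit by the conservation laws. Four further steps are
needed.

First, Fourier analysis and the billiard flow are both unavailable. We
use Ne\v cas's inequality \cite{N66} in space-time to show that
$\log F$ is close to a fixed finite-dimensional space of polynomials.
The boundary condition is used only on that space, which is why Lipschitz
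regularity suffices. Related inequalities appear in linear kinetic theory
\cite{AAMN24,DHHM22}.

Second, we have no pointwise bounds with which to control $\log F$. We
show instead that $\sqrt F$ is within $C\sqrt{D_v(F)}$ of the
exponential of a collision invariant, on every velocity ball. It suffices
that $F$ has bounded mass and is bounded below on some set of positive
measure. The proof uses Boltzmann's rotation fields, as in
\cite{D89,TV99}, and a Gram matrix inversion like that of \cite{D15}.
Square roots are used for a similar purpose in \cite{GSR09}.

Third, this weak lower bound must be generated at almost every point of
$\Omega$. Pointwise lower bounds go back to \cite{PW97,M05}, and were
obtained in smooth domains in \cite{Br15,Su25}. We need less, but with
constants that depend only on \eqref{eq:intro-bound} and the entropy. We
derive it from the microscopic estimate, applied to the indicator
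functions of the level sets of $F$.

Fourth, we control large velocities by a Povzner inequality
\cite{BGP04,D93} for $(\sqrt F-\sqrt G)^2$, where $G$ is the limit state.
Separating the tails in this way is in the spirit of \cite{GMM17}. Since
this quantity is quadratic, like the entropy, the two combine into a
functional that contracts on every unit time interval.

For a non-isothermal wall, we choose a Maxwellian $M$ slightly above the
steady state $G$ and consider $F+M-G$. This function is positive, and it
solves the Boltzmann equation up to a small error that is linear in
$F-G$. Its entropy relative to $M$ replaces Boltzmann's functional.

The results are stated in Section~\ref{sec:results}.
Sections~\ref{sec:transport} and~\ref{sec:distance} contain the linear
and nonlinear finite-time estimates, and Section~\ref{sec:nondeg} the
lower bound. Isothermal walls are treated in Section~\ref{sec:iso} and
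non-isothermal walls in Section~\ref{sec:ness}. The estimates that
involve only the velocity variable are proved in
Appendix~\ref{sec:micro}.

\section{Main results}\label{sec:results}

Fix
\begin{equation}\label{eq:k}
 k:=8b_1/b_0\ge8,\qquad m>k+4 .
\end{equation}
By a \emph{solution} we mean a nonnegative
$F\in C([0,\infty);L^1(\Omega\times\R^3))$ which solves \eqref{eq:BE} in
distributions, whose trace satisfies \eqref{eq:BC}, and such that
\begin{equation}\label{eq:qualitative}
 \av v^mF\in L^\infty((0,T)\times\Omega\times\R^3)
 \quad\text{for every }T<\infty .
\end{equation}
Condition \eqref{eq:qualitative} only serves to justify computations.
These norms may grow arbitrarily with $T$, and no constant depends on
them.

We recall why traces exist. By the area formula, almost every line of
direction $v$ meets $\dO$ transversally and in finitely many points. If
$u$ is bounded and $\Tr u$ is integrable, then $u$ is absolutely
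continuous on almost every characteristic segment, and its trace is the
limit along the segment. Traces thus inherit pointwise bounds, the chain
rule holds, and Fubini's theorem gives Green's formula
\begin{equation}\label{eq:Green}
 \frac d{dt}\iint\varphi u
 +\int_{\dO}\int_+(\varphi u-\varphi^\rf u^\rf)
 =\iint(u\,\Tr\varphi+\varphi\,\Tr u).
\end{equation}
Here $\iint$ is the integral over $\Omega\times\R^3$. Time derivatives
are understood in distributions.

There are two kinds of equilibria.
\begin{itemize}
\item[(S)] If $\alpha=0$ almost everywhere, let $\cK$ be the space of
functions $\sfa+\sfb(x)\cdot v+\sfc|v|^2$. Here $\sfa,\sfc\in\R$, and
$\sfb(x)=\xi_0+\xi_1\wedge x$ is a rigid field tangent to $\dO$. An
equilibrium is a function $\mu=e^q$ with $q\in\cK$ and $\sfc<0$. This
includes rotating Maxwellians when $\Omega$ is axisymmetric.
\item[(D)] Otherwise, let $\cK$ be the space of constants. An equilibrium
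is a positive multiple $\mu$ of $e^{-|v|^2/2}$.
\end{itemize}
By \eqref{eq:Green}, $\iint qF$ is conserved for each $q\in\cK$. If
$F(0)\ne0$, there is exactly one equilibrium such that
\begin{equation}\label{eq:conservation}
 \iint q\,(F(t)-\mu)=0\qquad\text{for all }q\in\cK,\ t\ge0 .
\end{equation}
It is the minimizer of $H(F(0)\mid\mu)$, which is strictly convex and
coercive as a function of $\log\mu$. From now on $\mu$ denotes this
equilibrium.

\begin{assumption}\label{ass:main}
For some $A,H_0<\infty$, one has $H(F(0)\mid\mu)\le H_0$ and
\[
 \int_{\R^3}\av v^\gamma F(t,x,v)\,dv\le A
 \quad\text{for a.e. }(t,x)\in(0,\infty)\times\Omega .
\]
\end{assumption}

We call $\Omega$, $\alpha$, the kernel, $\mu$, and $A$ the \emph{data}.

\begin{theorem}\label{thm:iso}
Let $\Omega$ be a bounded connected Lipschitz domain, let
$\alpha:\dO\to[0,1]$ be measurable, and let $\theta\equiv1$. There is
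$\lambda>0$ depending only on the data, and there are $C,T_0$ depending
only on the data and $H_0$, such that every solution satisfying
Assumption~\ref{ass:main} obeys
\begin{align*}
 H(F(t)\mid\mu)&\le Ce^{-\lambda t},&&t\ge0,\\
 \norm{\av v^k(F(t)-\mu)}_{L^1_{x,v}}&\le Ce^{-\lambda t/2},&&t\ge T_0 .
\end{align*}
\end{theorem}

\begin{theorem}\label{thm:ness}
Let $\Omega$ be as above, and assume case \textup{(D)}. There are
$\eta\in(0,\frac14)$ and $\delta,\lambda,C,T_0>0$, depending only on the
data and $H_0$, with the following property. Suppose that
$\norm{\theta-1}_\infty\le\delta$, and that $G$ is a time-independent
solution with
\begin{equation}\label{eq:G}
 \iint G=\iint\mu,\qquad |G-\mu|\le\delta\,e^{\eta|v|^2/2}\mu .
\end{equation}
Then every solution with the mass of $\mu$ that satisfies
Assumption~\ref{ass:main} obeys
\begin{equation}\label{eq:ness-decay}
 \norm{\av v^k(F(t)-G)}_{L^1_{x,v}}\le Ce^{-\lambda t},\qquad t\ge T_0 .
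\end{equation}
\end{theorem}

\begin{corollary}\label{cor:ness}
Consider hard spheres in a bounded connected smooth domain, with
$\alpha\equiv1$ and continuous $\theta$. For every mass and every
$A,H_0<\infty$ there is $\delta_0>0$ such that, if
$\norm{\theta-1}_\infty\le\delta_0$, every solution of that mass
satisfying Assumption~\ref{ass:main} converges as in
\eqref{eq:ness-decay} to the steady state constructed in \cite{EGKM13}.
In particular, no other steady solution of that mass satisfies
Assumption~\ref{ass:main}.
\end{corollary}

\begin{remark}[Scope]
The results are conditional, as are those of \cite{DV05,HJJLP26} and the
Boltzmann results of \cite{Lee26}. We do not prove that large data
generate global solutions satisfying \eqref{eq:intro-bound}, and we do
not claim convergence in $L^\infty$. The constants $A$ and $H_0$ are
arbitrary, and $F(0)$ may contain vacuum. No compactness argument is
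used. The geometry enters through Ne\v cas's inequality, a finite
covering of $\Omega$, a vector field transversal to $\dO$, and a seminorm
on a fixed finite-dimensional space.
\end{remark}

For $0<\kappa\le\frac12$, a function $f\ge0$ on $\R^3$ is called
\emph{$\kappa$-nondegenerate} if
\[
 |\{v\in B_{1/\kappa}:f(v)\ge\kappa\}|\ge\kappa .
\]
We denote by $\cF(A,\kappa)$ the set of such $f$ with
$\int\av v^\gamma f\,dv\le A$. Below, $c$ and $C$ may depend on the data,
on $H_0$, and on $\kappa$. They never depend on $F$, $\theta$, $\eta$,
$\delta$, or time. Dependence on a radius $R$ is shown by a subscript.

\section{A finite-time transport estimate with boundary}\label{sec:transport}

We use two standard facts about Lipschitz domains. The first is
Ne\v cas's inequality \cite{N66}. If $Z\subset\R^d$ is a bounded
connected Lipschitz domain and $l\ge1$, then
\begin{equation}\label{eq:Necas}
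 \inf_{\deg\pi<l}\norm{u-\pi}_{L^2(Z)}
 \le C_{Z,l}\norm{\nabla^lu}_{H^{-l}(Z)},\qquad u\in L^2(Z),
\end{equation}
where $\pi$ ranges over polynomials. It follows by duality and iteration
from the fact that the divergence maps $H_0^{j+1}(Z)^d$ onto the
functions of mean zero in $H_0^j(Z)$; see \cite[Section III.3]{Galdi}.

The second is the existence of $r\in(0,\frac14]$ and a smooth field $X$
on $\overline\Omega$ with $|X|\le\frac12$ and $X\cdot n\ge2r$ a.e.\ on
$\dO$ \cite[Lemma 1.5.1.9]{Grisvard}. Take $0\le\zeta_0\in C_c^\infty(B_r)$
with integral $1/r$, and put $\zeta(x,v)=\zeta_0(v-X(x))$. Then $\zeta$ is
supported in $|v|<1$, and for a.e.\ $x\in\dO$,
\begin{equation}\label{eq:zeta}
 \zeta(x,v)=0\ \text{ if }v\cdot n\le0,\qquad\int_+\zeta\ge1 .
\end{equation}

Let $I$ be an interval of length one and $\cO=I\times\Omega$.

\begin{lemma}[Transport coercivity]\label{lem:transport}
Let $w\in L^\infty(\cO\times B_1)$ with $\Tr w\in L^2(\cO;L^1(B_1))$. Let
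$p\in L^2(\cO;\cP)$ and $\bar w\in L^\infty(I\times\dO)$, and set
\begin{align*}
 \varepsilon={}&\norm{w-p}_{L^2(\cO\times B_1)}
 +\norm{\Tr w}_{L^2(\cO;L^1(B_1))}\\
 &+\int_I\int_{\dO}\int_+\one_{B_1}
 \bigl(|w-w^\rf|+\alpha|w-\bar w|\bigr).
\end{align*}
Then $\inf_{q\in\cK}\norm{p-q}_{L^2(\cO\times B_1)}\le C\varepsilon$,
where $C$ depends only on $\Omega$ and $\alpha$.
\end{lemma}

\begin{proof}
We first work in the interior. Write $p=\sfa+\sfb\cdot v+\sfc|v|^2$, so
that
\[
 \Tr p=\partial_t\sfa+v\cdot(\nabla_x\sfa+\partial_t\sfb)
 +\sum_{i,j}v_iv_j(\partial_i\sfb_j+\delta_{ij}\partial_t\sfc)
 +|v|^2v\cdot\nabla_x\sfc .
\]
The thirteen functions $1$, $v_i$, $v_iv_j$ $(i\le j)$, $v_i|v|^2$ are
linearly independent on $B_1$. Integrate $\Tr p=\Tr w+\Tr(p-w)$ against a
dual basis of polynomials in $v$. This shows that each of
\begin{equation}\label{eq:system}
 \partial_t\sfa,\qquad\partial_i\sfa+\partial_t\sfb_i,\qquad
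 \partial_i\sfb_j+\partial_j\sfb_i+2\delta_{ij}\partial_t\sfc,\qquad
 \partial_i\sfc
\end{equation}
has norm at most $C\varepsilon$ in $H^{-1}(\cO)$. Let $\nabla$ be the
space-time gradient. Since
\[
 \partial_t^3\sfc=\partial_t^2(\partial_1\sfb_1+\partial_t\sfc)
 -\partial_t\partial_1(\partial_1\sfa+\partial_t\sfb_1)
 +\partial_1^2\partial_t\sfa ,
\]
we get $\norm{\nabla^3\sfc}_{H^{-3}}\le C\varepsilon$. Now put
$\partial_0=\partial_t$, $\sfb_0=\sfa$, and
$S_{ij}=\partial_i\sfb_j+\partial_j\sfb_i$ for $0\le i,j\le3$. By
\eqref{eq:system} and the bound just proved,
$\norm{\nabla^2S_{ij}}_{H^{-3}}\le C\varepsilon$. The identity
\[
 2\partial_i\partial_j\sfb_l
 =\partial_iS_{jl}+\partial_jS_{il}-\partial_lS_{ij}
\]
then gives $\norm{\nabla^3(\sfa,\sfb)}_{H^{-3}}\le C\varepsilon$.

Let $\mathcal V$ be the finite-dimensional space of functions
$\sfa+\sfb\cdot v+\sfc|v|^2$ whose coefficients are polynomials of degree
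at most two in $(t,x)$. By \eqref{eq:Necas}, some $p_1\in\mathcal V$
satisfies $\norm{p-p_1}_{L^2(\cO\times B_1)}\le C\varepsilon$. The
expressions \eqref{eq:system} for $p_1$ are also $O(\varepsilon)$ in
$H^{-1}$. They are polynomials of bounded degree, so they are
$O(\varepsilon)$ in every norm. Hence $u=w-p_1$ satisfies
\begin{equation}\label{eq:u-small}
 \norm u_{L^1(\cO\times B_1)}+\norm{\Tr u}_{L^1(\cO\times B_1)}
 \le C\varepsilon .
\end{equation}

We turn to the boundary. Fix a nonzero $0\le\chi\in C_c^\infty(I)$. For
$q=\sfa+\sfb\cdot v+\sfc|v|^2\in\mathcal V$, define the seminorms
\begin{align*}
 \mathsf N_1(q)&=\norm{\Tr q}_{L^1(\cO\times B_1)},\\
 \mathsf N_2(q)&=\sup\Bigl\{\int_I\int_{\dO}\varphi\,\sfb\cdot n:
 \varphi\in C_c^1(I\times\overline\Omega),\ \norm\varphi_{C^1}\le1\Bigr\},\\
 \mathsf N_3(q)&=\int_I\int_{\dO}\chi\,\alpha\,
 \inf_{l\in\R}\int_+\zeta\,|q-l| .
\end{align*}
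We have seen that $\mathsf N_1(p_1)\le C\varepsilon$. On the boundary,
\[
 \int_+\one_{B_1}(u-u^\rf)
 =\int_+\one_{B_1}(w-w^\rf)-\frac{4\pi}{15}\,\sfb\cdot n ,
\]
where $\sfb$ is the coefficient of $p_1$. Formula \eqref{eq:Green} with
test function $\varphi\one_{B_1}$, together with \eqref{eq:u-small},
therefore gives $\mathsf N_2(p_1)\le C\varepsilon$. Next apply
\eqref{eq:Green} to $|u|$ with test function $\chi\zeta$. By
\eqref{eq:zeta} there is no incoming term, so
$\int_I\int_{\dO}\chi\int_+\zeta|u|\le C\varepsilon$. Taking $l=\bar w$
gives $\mathsf N_3(p_1)\le C\varepsilon$.

A seminorm on a finite-dimensional space controls the distance to its
kernel. It thus remains to show that the kernel of
$\mathsf N_1+\mathsf N_2+\mathsf N_3$ lies in $\cK$. For $q$ in this
kernel, the expressions \eqref{eq:system} vanish, and $\sfb\cdot n=0$ on
$I\times\dO$. Then $\sfc=\sfc(t)$ and
$\operatorname{div}\sfb=-3\sfc'(t)$. The divergence theorem forces
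$\sfc'=0$, so $\sfb(t,\cdot)$ is a rigid field. The field
$\nabla_x\sfa=-\partial_t\sfb$ is divergence free and tangent to $\dO$,
whence $\int_\Omega|\nabla_x\sfa|^2=0$. Therefore $\sfa$ is constant and
$\sfb$ does not depend on time. This settles case (S).

In case (D), $\mathsf N_3(q)=0$ shows that $q(x,\cdot)$ is constant on an
open set of velocities, for all $x$ in a subset of $\dO$ of positive
area. Thus $\sfc=0$, and $\sfb$ vanishes on that subset. The zeros of a
nonzero rigid field lie on a line, so $\sfb=0$.
\end{proof}

\section{Control of the distance to equilibrium}\label{sec:distance}

In case (S), put $M=\mu$. In case (D), put
\begin{equation}\label{eq:M}
 M=(1+\eta)e^{\eta|v|^2/2}\mu,\qquad0\le\eta\le\tfrac14 .
\end{equation}
In both cases $\Tr M=0$, $M^\rf=M$, and
$ce^{-C|v|^2}\le M\le Ce^{-c|v|^2}$. The next estimate is a functional
inequality: $f$ need not solve any equation.

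\begin{proposition}\label{prop:window}
Let $f$ be bounded on $\cO\times\R^3$, with
$f(t,x,\cdot)\in\cF(A,\kappa)$ almost everywhere and
$\Tr f\in L^2(\cO;L^1(B_1))$. Assume that $\iint q(f(t)-M)=0$ for all
$q\in\cK$ and a.e.\ $t\in I$. Given a measurable $y\ge0$ on $I\times\dO$,
set $\EE=(\sqrt f-\sqrt M)^2$ and
\begin{align*}
 \Gamma={}&\int_{\cO}D_v(f)+\norm{\Tr f}_{L^2(\cO;L^1(B_1))}^2\\
 &+\int_I\int_{\dO}\int_+
 \Bigl[(\sqrt f-\sqrt{f^\rf})^2+\alpha(\sqrt f-\sqrt{yM})^2\Bigr]\one_{B_1}.
\end{align*}
Then, for every $R\ge2/\kappa$,
\begin{equation}\label{eq:window}
 \int_{\cO}\int_{\R^3}\EE\le C_R\Gamma
 +C\int_{\cO}\int_{|v|\ge R}\av v^2\EE .
\end{equation}
The constant $C$ is independent of $R$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:micro}, applied to $\sqrt f$, and \eqref{eq:elementary}
provide $P(t,x,\cdot)\in\cP$ with uniformly bounded coefficients such
that
\begin{equation}\label{eq:micro-use}
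 \norm{\sqrt f-e^P}_{L^2(B_R)}^2\le C_RD_v(f)
 \quad\text{for all }R\ge2/\kappa .
\end{equation}
Put $p=2P-\log M$, and fix a constant $L$ with $|p|\le L$ on
$\cO\times B_1$. The truncated logarithm
\[
 \beta(s)=\max\{-L,\min\{\log s,L\}\}
\]
is Lipschitz both as a function of $s$ and as a function of $\sqrt s$. We
apply Lemma~\ref{lem:transport} with $w=\beta(f/M)$ and $\bar w=\beta(y)$.
On $B_1$ we have $p=\beta(e^{2P}/M)$, and so
\begin{align*}
 |w-p|&\le C|\sqrt f-e^P|,&|\Tr w|&\le C|\Tr f|,\\
 |w-w^\rf|&\le C|\sqrt f-\sqrt{f^\rf}|,&
 |w-\bar w|&\le C|\sqrt f-\sqrt{yM}| .
\end{align*}
Hence $\varepsilon\le C\sqrt\Gamma$. Let $q$ be the orthogonal projection
of $p$ onto $\cK$ in $L^2(\cO\times B_1)$, and let $\norm q$ be its norm
in that space. Then
\[
 \norm q\le C,\qquad|q(x,v)|\le C\norm q\av v^2,\qquad
 \norm{p-q}_{L^2(\cO\times B_1)}\le C\sqrt\Gamma .
\]
Both $p$ and $q$ are polynomials in $v$ with bounded coefficients.
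Combining the last bound with \eqref{eq:micro-use}, we obtain
\begin{equation}\label{eq:close}
 \norm{\sqrt f-\sqrt{Me^q}}_{L^2(\cO\times B_R)}
 +\norm{f-Me^q}_{L^1(\cO\times B_R)}\le C_R\sqrt\Gamma .
\end{equation}

It remains to show that $q$ is small. Set
\[
 X_R=\int_{\cO}\int_{B_R}M(e^{q/2}-1)^2,\qquad
 \tau_R=\int_{\cO}\int_{|v|\ge R}\av v^2\EE .
\]
Restricting to $B_1$ gives $X_R\ge c\norm q^2$, with $c$ independent of
$R$. By \eqref{eq:elementary} and the conservation hypothesis,
\[
 4X_R\le\int_{\cO}\int_{B_R}q(Me^q-M)
 =\int_{\cO}\int_{B_R}q(Me^q-f)-\int_{\cO}\int_{|v|\ge R}q(f-M).
\]
Since $|f-M|\le\EE+2\sqrt{M\EE}$, the right side is at most
\[
 C_R\norm q\sqrt\Gamma+C\norm q\,(\tau_R+\sqrt{\tau_R}).
\]
Using $\norm q\le C\min\{1,\sqrt{X_R}\}$ and Young's inequality, we find
$X_R\le C_R\Gamma+C\tau_R$. Together with \eqref{eq:close}, this proves
\eqref{eq:window}.
\end{proof}

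The entropy exceeds the squared Hellinger distance at large velocities
and at large values of $f$. The second effect is controlled by entropy
production.

\begin{lemma}\label{lem:entropy-upper}
For $f\in\cF(A,\kappa)$ and $\EE=(\sqrt f-\sqrt M)^2$,
\[
 \int\Phi(f\mid M)\,dv\le C\int\av v^2\EE\,dv+CD_v(f).
\]
\end{lemma}

\begin{proof}
If $f\le4M$, then $\Phi(f\mid M)\le9\EE$ by \eqref{eq:elementary}. If
$f>4M$, then $f\le4\EE$ and
\[
 \Phi(f\mid M)\le f\log(f/M)\le C\av v^2f+\one_{f\ge K}f\log f ,
\]
where $K$ is the constant of Lemma~\ref{lem:flogf}. That lemma bounds the
integral of the last term.
\end{proof}

\section{Nondegeneracy up to the boundary}\label{sec:nondeg}

The proof of the following result does not use the boundary condition.

\begin{proposition}\label{prop:nondeg}
Let $F$ be a solution with the mass of $\mu$ and with
$\int\av v^\gamma F\,dv\le A$ almost everywhere. Suppose that
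$H(F(t)\mid\mu)\le\bar H$ for $0\le t<T^*\le\infty$. There are $T_1$ and
$\kappa$, depending only on the data and $\bar H$, such that
$F(t,x,\cdot)\in\cF(A,\kappa)$ for a.e.\
$(t,x)\in(T_1,T^*)\times\Omega$.
\end{proposition}

\begin{proof}
\emph{Step 1: a set of positive measure.}
Let $\mathfrak m=\iint\mu$. Jensen's inequality for the probability
density $F/\mathfrak m$ gives
\[
 \iint\sqrt{F\mu}\ge\mathfrak m\,e^{-\bar H/(2\mathfrak m)} .
\]
Almost everywhere, $\int\sqrt{F\mu}\,dv\le C$. Suppose that
$F(t,x,\cdot)$ is not $\kappa_0$-nondegenerate. Then $\R^3$ is the union
of $\{F<\kappa_0\}$, $\{|v|\ge1/\kappa_0\}$, and a set of measure less
than $\kappa_0$. Cauchy--Schwarz on the last two sets gives
$\int\sqrt{F\mu}\,dv\le C\sqrt{\kappa_0}$. We can therefore fix
$\kappa_0,c_0>0$ such that, for a.e.\ $t<T^*$,
\begin{equation}\label{eq:seed}
 |\{x\in\Omega:F(t,x,\cdot)\text{ is $\kappa_0$-nondegenerate}\}|\ge2c_0 .
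\end{equation}

\emph{Step 2: a covering.}
Say that $x$ \emph{sees} a set $U$ if, for every $z\in U$, the segment
$[x,z]$ lies in $\Omega$ and has length less than one. By the cone
property, there is $r_0>0$ such that each $x\in\Omega$ sees a ball of
radius $r_0$. Choose a compact connected set $\Omega'\subset\Omega$ with
$|\Omega\setminus\Omega'|\le c_0$ that contains all points at distance at
least $r_0$ from $\dO$. Cover it by balls $U_1,\dots,U_{n_0}$, centered
in $\Omega'$, of a common radius
\[
 \varrho<\tfrac14\min\{1,r_0,\operatorname{dist}(\Omega',\dO)\}.
\]
Their intersection graph is connected. If $U_i\cap U_j\ne\emptyset$, then
every point of $U_j$ sees $U_i$. Moreover, every point of $\Omega$ sees
some $U_i$.

\emph{Step 3: propagation.}
We claim the following. Let $s\ge1$, and suppose that $F$ is
$\kappa_1$-nondegenerate on a set $S\subset(s,s+1)\times U_i$ with
$|S|\ge\sigma_1>0$. Then $F$ is $\kappa_2$-nondegenerate at almost every
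$(t,x)$ such that $s+2<t<s+3$ and $x$ sees $U_i$. Here $\kappa_2$, and
the constants in this step, may depend on $\kappa_1$ and $\sigma_1$.

Put $R=2/\kappa_1$. For $\epsilon>0$,
\[
 \Tr\min\{F,\epsilon\}=\one_{F<\epsilon}\bigl(Q^+(F,F)-\nu_FF\bigr),
 \qquad\nu_F\le C\av v^\gamma .
\]
Integrate this over $B_{2R}$ against a nonnegative cutoff in
$C_c^\infty((s-1,s+2)\times\Omega)$ that equals one on
$(s,s+1)\times U_i$. The result is
\begin{equation}\label{eq:small-values}
 \int_S\int_{B_{2R}}\one_{F<\epsilon}\,Q^+(F,F)\le C\epsilon .
\end{equation}
Define $\epsilon_0=\kappa_1$, $\epsilon_{j+1}=\epsilon_j^3$, and
$\Lambda_j(t,x)=\{v\in B_{2R}:F\ge\epsilon_j\}$. On $B_{2R}$,
\[
 Q^+(\one_{\Lambda_j},\one_{\Lambda_j})
 \le\min\{C,\epsilon_j^{-2}Q^+(F,F)\}.
\]
We use the first bound on $\Lambda_{j+1}\setminus\Lambda_j$ and the
second on $B_{2R}\setminus\Lambda_{j+1}$. Lemma~\ref{lem:sets}(i) and
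\eqref{eq:small-values} give
\[
 \int_S|B_R\setminus\Lambda_j|
 \le C\int_S|\Lambda_{j+1}\setminus\Lambda_j|+C\epsilon_j .
\]
The right side is summable in $j$, and the left side is nonincreasing.
Hence $\int_S|B_R\setminus\Lambda_j|\le C/(j+1)$. Choose $j$ so that this
is at most $\epsilon_*\sigma_1/2$, with $\epsilon_*$ as in
Lemma~\ref{lem:sets}(ii). Then $|B_2\setminus\Lambda_j|\le\epsilon_*$ on
a set $S'\subset S$ of measure at least $\sigma_1/2$. By that lemma,
\[
 Q^+(F,F)\ge c\quad\text{a.e.\ on }S'\times B_1 .
\]

Now let $s+2<t<s+3$, let $x$ see $U_i$, and put
\[
 \psi(v)=\int_1^3\one_{S'}(t-\tau,x-\tau v)\,d\tau\le2 .
\]
This function vanishes outside $B_1$. The segments that contribute to it
lie in $\Omega$, and $\nu_F\le C$ along them. Duhamel's formula thus
gives $F(t,x,v)\ge c\psi(v)$ for almost every such $(t,x,v)$. The change
of variables $z=x-\tau v$ shows that $\int\psi\,dv\ge|S'|/27$. Hence
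$\psi\ge c$ on a subset of $B_1$ of measure at least $c$, and the claim
follows.

\emph{Step 4: conclusion.}
Let $s\ge1$ and $s+1\le T^*$. By \eqref{eq:seed}, the hypothesis of
Step~3 holds for some $i$, with $\kappa_1=\kappa_0$ and
$\sigma_1=c_0/n_0$. After $l$ applications of Step~3, $F$ is uniformly
nondegenerate on $(s+2l,s+2l+1)\times U_j$ for all $j$ within graph
distance $l$ of $i$. When $l=n_0$, this includes every ball. One more
application reaches almost every point of
$(s+2n_0+2,s+2n_0+3)\times\Omega$. We may take $T_1=2n_0+3$.
\end{proof}

\section{The isothermal wall: exponential entropy decay}\label{sec:iso}

\subsection{Entropy balance and velocity tails}
The first two lemmas allow variable $\theta$, for use in
Section~\ref{sec:ness}. The boundary term on the left of
\eqref{eq:balance} is that of Darroz\`es and Guiraud \cite{DG66}.

\begin{lemma}\label{lem:balance}
Every solution satisfies
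\begin{equation}\label{eq:balance}
 \frac d{dt}H(F\mid\mu)+\int_\Omega D_v(F)
 +\int_{\dO}\alpha\int_+\Phi(F\mid J_FW_1)
 \le2\int_{\dO}\alpha J_F(\theta-1-\log\theta).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:Green} to $\Phi(F+\epsilon\mu\mid\mu)$, whose transport
derivative is $Q(F,F)\log(F/\mu+\epsilon)$, and let
$\epsilon\downarrow0$. By \eqref{eq:qualitative}, the gain term converges
by monotone convergence, and all the other terms by dominated
convergence. In particular, $Q^+(F,F)\log(F/\mu)$ is integrable on finite
time intervals. The usual symmetrization is then legitimate and yields
$-D_v(F)$.

In case (S) there is no boundary flux. In case (D), convexity and
\eqref{eq:BC} bound the outgoing flux from below by
\[
 \alpha\int_+\bigl[\Phi(F\mid\mu)-\Phi(J_FW_\theta\mid\mu)\bigr]
 =\alpha\int_+\Phi(F\mid J_FW_1)-\alpha J_F\int_+\Phi(W_\theta\mid W_1).
\]
The equality holds because $\mu=J_\mu W_1$, and because $F$ and
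$J_FW_\theta$ have the same flux. The last integral equals
$2(\theta-1-\log\theta)$.
\end{proof}

For $f\ge0$ with $\int\av v^\gamma f\le A$, factor $f'f_*'-ff_*$ as a
difference of squares. Cauchy--Schwarz and \eqref{eq:elementary} give
\begin{equation}\label{eq:Q-D}
 \norm{Q(f,f)}_{L^1_v}^2\le CD_v(f)\int Bff_*\le CD_v(f).
\end{equation}

Let $G$ be a time-independent solution with the mass of $\mu$ and with
$G\le Ce^{-c|v|^2}$. Define
\begin{gather*}
 \sfe=\sqrt F-\sqrt G,\qquad E=\sfe^2,\qquad
 j=(\sqrt{J_F}-\sqrt{J_G})^2,\\
 Y_l=\iint\av v^lE,\qquad\UU=Y_{k+\gamma}+\int_{\dO}\alpha j .
\end{gather*}

\begin{lemma}\label{lem:tails}
Suppose that, during some time interval, $F(t,x,\cdot)\in\cF(A,\kappa)$
almost everywhere and
\begin{equation}\label{eq:j-hyp}
 \alpha j\le C_0\int_+\zeta E+\mathfrak d\quad\text{a.e.\ on }\dO ,
\end{equation}
where $\mathfrak d\ge0$. Then there is a continuous function
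$\widetilde Y$ on that interval, with $Y_k\le\widetilde Y\le CY_k$, such
that
\begin{equation}\label{eq:tails}
 \widetilde Y'+c\,\UU\le CY_0+C\int_{\dO}\mathfrak d .
\end{equation}
The constants may also depend on $C_0$.
\end{lemma}

\begin{proof}
Write $\Upsilon(r,s)=(\sqrt r-\sqrt s)^2$. By convexity and homogeneity,
$\nabla\Upsilon(z)\cdot z'\le\Upsilon(z')$ for all $z\in(0,\infty)^2$ and
$z'\in[0,\infty)^2$. Apply the chain rule to
$\Upsilon(F+\epsilon,G+\epsilon)$, and use this inequality and Jensen's
inequality on the gain terms. The loss terms are dominated by
$C\av v^\gamma(F+G)$, so we may let $\epsilon\downarrow0$. We obtain
\begin{equation}\label{eq:E-ineq}
 \Tr E\le\int B\,\Upsilon(F'F_*',G'G_*')\,d\sigma dv_*
 -\nu_FE-\sfe\sqrt G\,\nu_{F-G},
\end{equation}
in the sense that \eqref{eq:Green} holds as an inequality for
nonnegative test functions.

Put $\phi=\av v^k$ and $\Sigma=\av v^2+\av{v_*}^2$. We have
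$\av{v'}^2,\av{v_*'}^2=\frac12\Sigma(1\pm\xi\cdot\sigma)$ for some
$|\xi|\le1$. Since $(1+s)^{k/2}+(1-s)^{k/2}$ increases with $|s|$,
\[
 \int_{\Sph^2}(\phi'+\phi_*')\,d\sigma\le\frac{16\pi}{k+2}\Sigma^{k/2}.
\]
For $|v_*|\le|v|$ we also have
$\Sigma^{k/2}\le\phi+C\av v^{k-\gamma}\av{v_*}^\gamma$ and
$|v-v_*|^\gamma\le2\av v^\gamma$. Furthermore,
\[
 \Upsilon(FF_*,GG_*)=(\sfe\sqrt{F_*}+\sqrt G\,\sfe_*)^2\le2EF_*+2GE_* .
\]
By the collision symmetries, the integral of $\phi$ times the first term
on the right of \eqref{eq:E-ineq} equals
\[
 \int_{|v_*|\le|v|}B\,\Upsilon(FF_*,GG_*)(\phi'+\phi_*')\,d\sigma dv_*dv .
\]
Since $\nu_F\ge4\pi b_0\int|v-v_*|^\gamma F_*\,dv_*$, this is at most
\[
 \frac{8b_1}{(k+2)b_0}\int\phi\,\nu_FE\,dv+C\int\phi E\,dv .
\]
The first coefficient is $k/(k+2)<1$, by \eqref{eq:k}.

For the last term in \eqref{eq:E-ineq}, Cauchy--Schwarz gives
\begin{equation}\label{eq:L1-E}
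 \int\av v^\gamma|F-G|\,dv\le C\Bigl(\int\av v^\gamma E\,dv\Bigr)^{1/2}.
\end{equation}
The Gaussian bound on $G$ then implies
$\int\phi|\sfe|\sqrt G\,|\nu_{F-G}|\,dv\le C\int\av v^\gamma E\,dv$.
Also, $\nu_F\ge c\av v^\gamma$ by Lemma~\ref{lem:flogf}. At the wall,
\eqref{eq:BC} and the convexity and homogeneity of $\Upsilon$ give
$E^\rf\le(1-\alpha)E+\alpha jW_\theta$. Altogether,
\begin{equation}\label{eq:Yk}
 Y_k'+cY_{k+\gamma}\le CY_k+C_1\int_{\dO}\alpha j .
\end{equation}

Next, test \eqref{eq:E-ineq} with $\zeta$. By \eqref{eq:zeta},
\eqref{eq:L1-E}, and the above bound on $\Upsilon(FF_*,GG_*)$,
\begin{equation}\label{eq:trace-E}
 \frac d{dt}\iint\zeta E+\int_{\dO}\int_+\zeta E\le CY_\gamma .
\end{equation}
Set $\widetilde Y=Y_k+(C_1+1)C_0\iint\zeta E$. Combining
\eqref{eq:j-hyp}, \eqref{eq:Yk}, and \eqref{eq:trace-E}, we obtain
\[
 \widetilde Y'+cY_{k+\gamma}+\int_{\dO}\alpha j
 \le CY_k+C\int_{\dO}\mathfrak d .
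\]
Finally, $Y_k\le\epsilon Y_{k+\gamma}+C_\epsilon Y_0$ for every
$\epsilon>0$.
\end{proof}

\subsection{Proof of the decay statement}
The closing argument is stated with an error parameter $\omega$. It is
zero for isothermal walls.

\begin{lemma}\label{lem:closing}
On $[T_1,T^*)$, let $\HH$ be continuous with $0\le\HH\le C$, let
$\DD\ge0$ be locally integrable, and let $\widetilde Y$ be continuous
with $Y_k\le\widetilde Y\le CY_k$. Assume that, for all large $R$ and all
intervals $I\subset(T_1,T^*)$ of length one,
\begin{align}
 \HH'+\DD&\le\omega(\UU+\DD),\label{eq:c1}\\
 \widetilde Y'+c\,\UU&\le C(Y_0+\DD),\label{eq:c2}\\
 \int_IY_0&\le C_R\int_I(\DD+\omega\UU)+CR^{2-k}\int_I\UU,\label{eq:c3}\\
 \HH&\le C(\UU+\DD).\label{eq:c4}
\end{align}
There are $\omega_0,\lambda,C'>0$, depending only on the constants above
and the data, such that $0\le\omega\le\omega_0$ implies
\[
 \HH(t)+Y_k(t)\le C'e^{-\lambda t},\qquad T_1+1\le t<T^* .
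\]
\end{lemma}

\begin{proof}
Let $c,C$ be the constants in \eqref{eq:c2} and \eqref{eq:c3}. Fix $R$
with $C^2R^{2-k}\le c/4$, and put $K=2(C+CC_R+1)$. Choose
$\omega_0\le\frac12$ so that $K\omega_0\le c/4$; then also
$CC_R\omega_0\le c/4$. By \eqref{eq:c1} and \eqref{eq:c2}, the function
$\LL=\widetilde Y+K\HH$ satisfies
\begin{equation}\label{eq:L-diff}
 \LL'+\tfrac34c\,\UU+(CC_R+1)\DD\le CY_0 .
\end{equation}
Integrating and using \eqref{eq:c3}, we get
\[
 \LL(t+1)+\int_t^{t+1}\bigl(\tfrac14c\,\UU+\DD\bigr)\le\LL(t).
\]
From now on the constants may change. By \eqref{eq:c4},
$\LL\le C(\UU+\DD)$. By \eqref{eq:L-diff}, $\LL'\le C\LL$, so
$\LL(t+1)\le C\int_t^{t+1}\LL$. Therefore
\begin{equation}\label{eq:contraction}
 (1+c)\,\LL(t+1)\le\LL(t).
\end{equation}

It remains to bound $\LL$ at a starting time. Mass conservation gives
$Y_0\le2\iint\mu$. H\"older's inequality then gives
$\UU\ge Y_{k+\gamma}\ge cY_k^{1+\gamma/k}$. Since $\HH$ is bounded,
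\eqref{eq:L-diff} implies $\LL'\le C-c\LL^{1+\gamma/k}$. Because
$\gamma>0$, it follows that $\LL\le C$ on $[T_1+1,T^*)$, whatever the
value of $\LL(T_1)$. Iterating \eqref{eq:contraction} completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Take $G=M=\mu$ and $y=J_F/J_\mu$, and set
\[
 \HH=H(F\mid\mu),\qquad
 \DD=\int_\Omega D_v(F)+\int_{\dO}\alpha\int_+\Phi(F\mid y\mu).
\]
In case (D), $y\mu=J_FW_1$. In case (S), the boundary term is absent.
Lemma~\ref{lem:balance} gives \eqref{eq:c1} with $\omega=0$, and hence
$\HH\le H_0$. Proposition~\ref{prop:nondeg} therefore applies with
$T^*=\infty$. For $t>T_1$, Lemma~\ref{lem:entropy-upper} gives
\eqref{eq:c4}.

Since $j=J_\mu(\sqrt y-1)^2$, \eqref{eq:zeta} and the triangle inequality
show that
\begin{equation}\label{eq:j-iso}
 j\le C\int_+\zeta(\sqrt{y\mu}-\sqrt\mu)^2
 \le C\int_+\zeta E+C\int_+\Phi(F\mid y\mu).
\end{equation}
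Thus Lemma~\ref{lem:tails} gives \eqref{eq:c2}. By \eqref{eq:BC} and
convexity,
\[
 (\sqrt F-\sqrt{F^\rf})^2\le\alpha(\sqrt F-\sqrt{y\mu})^2
 \le\alpha\,\Phi(F\mid y\mu).
\]
Together with \eqref{eq:Q-D}, this shows that $\Gamma\le C\int_I\DD$ in
Proposition~\ref{prop:window}, applied to $f=F$. Its conservation
hypothesis is \eqref{eq:conservation}. Hence \eqref{eq:c3} holds.

Lemma~\ref{lem:closing} now gives $\HH+Y_k\le Ce^{-\lambda t}$ for
$t\ge T_1+1$. Before that time, $\HH\le H_0$. The weighted estimate
follows from $|F-\mu|\le E+2\sqrt{\mu E}$, which implies
\begin{equation}\label{eq:L1-Y}
 \norm{\av v^k(F-\mu)}_{L^1_{x,v}}\le Y_k+C\sqrt{Y_k}.
\end{equation}
So far $\lambda$ may depend on $H_0$. But $\HH\le1$ after a time
depending only on the data and $H_0$. Restarting at that time with
$H_0=1$ gives a rate that depends only on the data.
\end{proof}

\section{Application to non-isothermal walls}\label{sec:ness}

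Throughout this section we are in case (D). We assume \eqref{eq:G} and
$\norm{\theta-1}_\infty\le\delta$, with $0<\eta<\frac14$ and
$\delta\le c\eta$ for a small constant $c$. The values of $\eta$ and
$\delta$ are fixed at the end. With $M$ as in \eqref{eq:M}, put
\[
 N=M-G,\qquad h=F-G,\qquad f=F+N=M+h .
\]
From \eqref{eq:G} and $1-e^{-s}\le s$, we obtain
\begin{equation}\label{eq:N}
 \tfrac14\eta M\le N\le\min\{1,2\eta\av v^2\}M .
\end{equation}
In particular $f\ge\eta M/4$. If $F(t,x,\cdot)\in\cF(A,\kappa)$, then
$f(t,x,\cdot)\in\cF(A+C,\kappa)$. Also $\iint(f-M)=0$. Since $Q(M,M)=0$,
\begin{equation}\label{eq:f}
 \Tr f=Q(f,f)-S,\qquad S=Q(N,h)+Q(h,N).
\end{equation}
The function $h$ satisfies the linear condition \eqref{eq:BC}, so
\begin{equation}\label{eq:f-BC}
 f^\rf=(1-\alpha)f+\alpha f_w,\qquad f_w=M+J_hW_\theta .
\end{equation}
We keep the notation $E,j,Y_l,\UU$ of Section~\ref{sec:iso} for the pair
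$F,G$. In addition, we set $\EE=(\sqrt f-\sqrt M)^2$, $y=J_f/J_M$, and
\[
 \HH=H(f\mid M),\qquad
 \DD=\int_\Omega D_v(f)+\int_{\dO}\alpha\int_+\Phi(f\mid yM).
\]
Adding $N$ to both $F$ and $G$ brings their square roots closer, so
$\EE\le E$.

\begin{lemma}\label{lem:shift-boundary}
One has $f_w\ge0$, $J_{f_w}=J_f$, and
\begin{equation}\label{eq:shift-boundary}
 \int_+\Phi(f_w\mid yM)\le C\eta\,j,\qquad
 j\le C\int_+\zeta E+C\int_+\Phi(f\mid yM).
\end{equation}
\end{lemma}

\begin{proof}
The flux identity is immediate. By \eqref{eq:G}, $|J_G-J_\mu|\le C\delta$.
Since $\delta\le c\eta$, it follows that
\[
 J_GW_\theta\le(1+C\delta)e^{\eta|v|^2/2}\mu\le M .
\]
Hence $f_w=J_FW_\theta+M-J_GW_\theta\ge0$.

We have $M=J_MW_{\theta_\eta}$ with $\theta_\eta=(1-\eta)^{-1}\ge\theta$.
The ratio $r=W_\theta/W_{\theta_\eta}$ therefore satisfies
$|r-1|\le C\eta\av v^2$. Moreover, $f_w-yM=(y-1)(r-1)M$, and
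$y\ge\eta/4$ by \eqref{eq:N}. By \eqref{eq:elementary},
\[
 \int_+\Phi(f_w\mid yM)\le C\eta^2\,\frac{(y-1)^2}y
 \le C\eta(\sqrt y-1)^2 .
\]
Next, $J_f-J_M=J_F-J_G$ and $0\le J_N\le CJ_G$. Hence
\[
 J_M(\sqrt y-1)^2\le j\le C(\sqrt y-1)^2 .
\]
The left inequality proves the first estimate in
\eqref{eq:shift-boundary}. The right one, the argument of
\eqref{eq:j-iso} for $f$ and $M$, and $\EE\le E$ prove the second.
\end{proof}

\begin{lemma}\label{lem:shift-collision}
Let $\ell=\log(f/M)$ and $L_\eta=\log(4/\eta)$. At almost every point
where $F(t,x,\cdot)\in\cF(A,\kappa)$,
\begin{equation}\label{eq:shift-collision}
 -\int S\ell\,dv\le C\eta L_\eta\Bigl(\int\av v^3E\,dv+D_v(f)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Delta\ell=\ell'+\ell_*'-\ell-\ell_*$ and $u=\sqrt{f/M}-1$. Then
\[
 \int S\ell\,dv=\int BhN_*\,\Delta\ell,\qquad h=2Mu+\EE,\qquad\EE=Mu^2 .
\]
The bound $f\ge\eta M/4$ gives $\ell\ge-L_\eta$ and $|\ell|\le CL_\eta|u|$.

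For the part $2Mu$, we use \eqref{eq:N}, Cauchy--Schwarz, and the
invariance of the measure $BMM_*\,d\sigma dv_*dv$ under collisions:
\begin{align*}
 \int BM|u|N_*|\Delta\ell|
 &\le C\eta L_\eta\int BMM_*\av{v_*}^2|u|
 \bigl(|u|+|u_*|+|u'|+|u_*'|\bigr)\\
 &\le C\eta L_\eta\int\av v^\gamma\EE\,dv .
\end{align*}
The part $\EE$ is nonnegative, so the one-sided bound
$-\Delta\ell\le2L_\eta+\ell^++\ell_*^+$ suffices. By \eqref{eq:N} and
$\ell^+\le2\sqrt{f/M}$,
\[
 \int\av v^\gamma N(1+\ell^+)\,dv
 \le C\eta\int\av v^3\bigl(M+\sqrt{Mf}\bigr)\,dv\le C\eta .
\]
Consequently,
\[
 -\int B\EE N_*\,\Delta\ell
 \le C\eta\int\av v^\gamma\EE\,(L_\eta+\ell^+)\,dv .
\]
Where $\ell>0$ we have $\EE\le f$, and thus
$\EE\ell^+\le C\av v^2\EE+\one_{f\ge K}f\log f$. Lemma~\ref{lem:flogf}
and $\EE\le E$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ness}]
The entropy $H(F\mid\mu)$ is no longer monotone, so we use a continuity
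argument. We need three preliminary bounds.

First, apply \eqref{eq:Green} to $F$ with test function $\zeta(x,-v)$.
On the boundary, this function is supported on incoming velocities in
$B_1$, where $F\ge c\alpha J_F$. All the other terms are bounded, by
Assumption~\ref{ass:main}. Hence $\int_0^t\int_{\dO}\alpha J_F\le C(1+t)$,
and Lemma~\ref{lem:balance} gives
\begin{equation}\label{eq:slow-growth}
 H(F(t)\mid\mu)\le H_0+C\delta^2(1+t).
\end{equation}

Second, $\Phi$ is subadditive, so
$\Phi(f\mid M)\le\Phi(F\mid M/2)+\Phi(N\mid M/2)$. Since $\mu\le M$ and
$N\le M$, this gives
\begin{equation}\label{eq:H-compare}
 \HH\le H(F\mid\mu)+C .
\end{equation}

Third, we have
\[
 \Phi(F\mid\mu)\le f\log^+f+C\av v^2F+\mu,\qquad
 f\log^+f\le\Phi(f\mid M)+Cf,
\]
and $F\le2E+2G$. So there is $C_*$, depending only on $\Omega$ and $\mu$,
such that
\begin{equation}\label{eq:Cstar}
 \HH+Y_k\le1\quad\Longrightarrow\quad H(F\mid\mu)\le C_* .
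\end{equation}

Put $\bar H=\max\{H_0,C_*\}+2$. Let $T^*$ be the first time at which the
continuous function $H(F(t)\mid\mu)$ equals $\bar H$, with $T^*=\infty$
if there is none. Proposition~\ref{prop:nondeg} provides $T_1$ and
$\kappa$, independent of $\eta$ and $\delta$. We verify the hypotheses of
Lemma~\ref{lem:closing} on $[T_1,T^*)$ with
\[
 \omega=C\eta L_\eta .
\]
The function $\HH$ is bounded there by \eqref{eq:H-compare}.

Apply \eqref{eq:Green} to $\Phi(f\mid M)$. All the integrals converge,
because $|\ell|$ is bounded by a multiple of $\av v^2$ on each finite
time interval. By \eqref{eq:f-BC}, convexity, and $J_{f_w}=J_f$, the
outgoing flux is at least
\[
 \alpha\int_+\bigl[\Phi(f\mid M)-\Phi(f_w\mid M)\bigr]
 =\alpha\int_+\bigl[\Phi(f\mid yM)-\Phi(f_w\mid yM)\bigr].
\]
Therefore \eqref{eq:f}, \eqref{eq:shift-boundary}, and
\eqref{eq:shift-collision} give \eqref{eq:c1}. Lemma~\ref{lem:tails} and
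the second bound in \eqref{eq:shift-boundary} give \eqref{eq:c2}.
Lemma~\ref{lem:entropy-upper} and $\EE\le E$ give \eqref{eq:c4}.

For \eqref{eq:c3}, we apply Proposition~\ref{prop:window} to $f$. By
\eqref{eq:Q-D}, \eqref{eq:L1-E}, and \eqref{eq:N},
\[
 \norm{\Tr f}_{L^1_v}^2\le CD_v(f)+C\eta^2\int\av v^\gamma E\,dv .
\]
At the wall,
\[
 (\sqrt f-\sqrt{f^\rf})^2\le\alpha(\sqrt f-\sqrt{f_w})^2
 \le2\alpha\,\Phi(f\mid yM)+2\alpha\,\Phi(f_w\mid yM).
\]
Hence $\Gamma\le C\int_I(\DD+\eta\,\UU)$, and \eqref{eq:window} gives
\eqref{eq:c3} with $\iint\EE$ in place of $Y_0$. To pass from $\EE$ to
$E$, note that $N\le G$ wherever $4\eta\av v^2\le1$, by \eqref{eq:N}.
There $\sqrt f+\sqrt M\le3(\sqrt F+\sqrt G)$, and so $E\le9\EE$.
Elsewhere $E\le4\eta\av v^2E$. Thus $Y_0\le9\iint\EE+4\eta\,\UU$, and
\eqref{eq:c3} follows.

None of the constants in \eqref{eq:c1}--\eqref{eq:c4}, apart from
$\omega$, depends on $\eta$ or $\delta$. Fix $\eta$ so small that
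$\omega\le\omega_0$. Lemma~\ref{lem:closing} gives
\begin{equation}\label{eq:ness-final}
 \HH(t)+Y_k(t)\le C'e^{-\lambda t},\qquad T_1+1\le t<T^* .
\end{equation}
Choose $T_0\ge T_1+1$ with $C'e^{-\lambda T_0}\le1$. Then choose
$\delta\le c\eta$ so small that the last term in \eqref{eq:slow-growth}
is at most one for $t\le T_0$. On $[0,T^*)$ we now have
$H(F\mid\mu)\le\bar H-1$: by \eqref{eq:slow-growth} before $T_0$, and by
\eqref{eq:Cstar} and \eqref{eq:ness-final} afterwards. Hence
$T^*=\infty$. Estimate \eqref{eq:L1-Y} holds with $G$ in place of $\mu$,
and \eqref{eq:ness-decay} follows after replacing $\lambda$ by
$\lambda/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ness}]
Write $\delta_1=\norm{\theta-1}_\infty$. For small $\delta_1$,
\cite[Theorem 1.1]{EGKM13} provides a nonnegative steady solution $G$
with the prescribed mass such that
\[
 \norm{e^{\varsigma|v|^2}\mu^{-1/2}(G-\mu)}_{L^\infty_{x,v}}
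 \le C_\varsigma\delta_1
\]
for each fixed $\varsigma\in[0,\frac14)$, once $\delta_1$ is small enough
that, in particular, $\varsigma<1/(4+2\delta_1)$. Let $\eta$ and $\delta$
be given by Theorem~\ref{thm:ness}, and take
$\varsigma=\frac14-\frac\eta2$. Then \eqref{eq:G} holds for all
sufficiently small $\delta_1$, and the theorem applies. A steady solution
that converges to $G$ is equal to $G$.
\end{proof}

\appendix
\section{Microscopic estimates without pointwise bounds}\label{sec:micro}

In this appendix, functions depend only on velocity. For $g\in L^2(\R^3)$,
set
\[
 \Delta_R(g)^2=\int_{B_R\times B_R\times\Sph^2}
 B\,(g'g_*'-gg_*)^2\,d\sigma dv_*dv .
\]
By \eqref{eq:elementary}, $\Delta_R(\sqrt f)^2\le D_v(f)$. If $f$ is
$\kappa$-nondegenerate, so is $\sqrt f$.

\begin{lemma}\label{lem:micro}
Let $g$ be $\kappa$-nondegenerate with $\norm g_{L^2(\R^3)}\le L$. There
is $P\in\cP$, depending measurably on $g$ and with coefficients bounded
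by $C$, such that
\[
 \norm{g-e^P}_{L^2(B_R)}\le C_R\Delta_R(g)
 \quad\text{for every }R\ge2/\kappa .
\]
The constants depend only on $\kappa$, $L$, the kernel, and, where
indicated, $R$.
\end{lemma}

\begin{proof}
The operator $\mathbf L=(v-v_*)\wedge(\nabla_v-\nabla_{v_*})$ generates
rotations of $v-v_*$ at fixed $v+v_*$. If
$\Xi\in C_c^\infty(B_R\times B_R)$, then $\mathbf L\Xi$ has mean zero on
each sphere on which $v+v_*$ and $|v-v_*|$ are fixed. The function
$\int g'g_*'\,d\sigma$ is constant on these spheres. Therefore
\[
 4\pi\int gg_*\,\mathbf L\Xi\,dv_*dv
 =\int(gg_*-g'g_*')\,\mathbf L\Xi\,d\sigma dv_*dv .
\]
Since $|\mathbf L\Xi|\le2|v-v_*||\nabla\Xi|$ and $|v-v_*|^2/B\le C_R$ on
$B_R\times B_R$, Cauchy--Schwarz gives
\begin{equation}\label{eq:rotation}
 \Bigl|\int gg_*\,\mathbf L\Xi\,dv_*dv\Bigr|
 \le C_R\Delta_R(g)\norm\Xi_{H^1}.
\end{equation}

Fix $0\le\chi_0\in C_c^\infty(B_{2/\kappa})$ equal to one on
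$B_{1/\kappa}$. For an affine function $l$, let $\norm l$ be the norm of
its coefficients. If $\epsilon$ is small in terms of $\kappa$, the set
$\{v\in B_{1/\kappa}:|l(v)|<\epsilon\norm l\}$ has measure at most
$\kappa/2$. Nondegeneracy thus implies
\begin{equation}\label{eq:Gram}
 \int\chi_0\,g\,l^2\,dv\ge c\norm l^2 .
\end{equation}
Inverting this Gram matrix, we find affine $l_1,l_2,l_3$ with bounded
coefficients such that $\psi_i=\chi_0l_i$ satisfies
\[
 \int g\psi_i\,dv=0,\qquad\int g\psi_i\,v\,dv=-e_i .
\]
Take $\Xi=\chi(v)\psi_i(v_*)$ with $\chi\in C_c^\infty(B_R)$. Then
\[
 \int g_*\,\mathbf L\Xi\,dv_*=e_i\wedge\nabla\chi-\chi V_i,\qquad
 V_i(v)=\int g_*\,(v-v_*)\wedge\nabla\psi_i(v_*)\,dv_* .
\]
Thus \eqref{eq:rotation} says that
\begin{equation}\label{eq:ODE}
 \norm{e_i\wedge\nabla g+gV_i}_{H^{-1}(B_R)}\le C_R\Delta_R(g),
 \qquad i=1,2,3 .
\end{equation}

The triple $V=(V_1,V_2,V_3)$ is bounded in the finite-dimensional space
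of triples of the form $V_i(v)=v\wedge a_i+a_i'$. On this space, consider
the linear map $(\mathsf SV)_{ij}=e_j\cdot V_i+e_i\cdot V_j$.
Symmetrizing \eqref{eq:ODE} eliminates $\nabla g$ and gives
\[
 \norm{g\,(\mathsf SV)_{ij}}_{H^{-1}(B_R)}\le C_R\Delta_R(g).
\]
Testing with $\chi_0(\mathsf SV)_{ij}$ and using \eqref{eq:Gram}, we get
$\norm{\mathsf SV}\le C_R\Delta_R(g)$.

We identify the kernel of $\mathsf S$. If $\mathsf SV=0$, then
$V_i=e_i\wedge(\mathsf Mv+\xi)$ for some matrix $\mathsf M$ and vector
$\xi$. Comparing linear parts gives $e_i\wedge\mathsf Mv=v\wedge a_i$,
which is orthogonal to $v$. Hence $\mathsf Mv\wedge v=0$ for all $v$, and
$\mathsf M$ is a multiple of the identity. The kernel therefore consists
of the triples $(-e_i\wedge\nabla P_1)_i$ with
$P_1=\sfb\cdot v+\sfc|v|^2$.

Let $P_1$ correspond to the orthogonal projection of $V$ onto this
kernel. It has bounded coefficients and does not depend on $R$. Replacing
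$V$ by its projection in \eqref{eq:ODE} costs at most $C_R\Delta_R(g)$.
It follows that $\nabla g-g\nabla P_1$, and hence $\nabla(ge^{-P_1})$,
has norm at most $C_R\Delta_R(g)$ in $H^{-1}(B_R)$. By \eqref{eq:Necas},
\[
 \norm{ge^{-P_1}-\bar g}_{L^2(B_R)}\le C_R\Delta_R(g)
\]
for some constant $\bar g$. After enlarging $C_R$, we may take $\bar g$
to be the mean of $ge^{-P_1}$ over $B_{1/\kappa}$. This mean lies between
two positive constants. Set $P=P_1+\log\bar g$. Each step defining $P$ is
continuous in $g\in L^2$, which gives measurability.
\end{proof}

\begin{lemma}\label{lem:sets}
\textup{(i)} Let $R=2/\kappa$, and let $\Lambda\subset B_{2R}$ satisfy
$|\Lambda\cap B_{1/\kappa}|\ge\kappa$. Then
\[
 |B_R\setminus\Lambda|\le C\int_{B_{2R}\setminus\Lambda}
 Q^+(\one_\Lambda,\one_\Lambda)\,dv .
\]
\textup{(ii)} There are $\epsilon_*,c>0$ such that, if $f\ge0$ and
$|B_2\setminus\{f\ge\epsilon\}|\le\epsilon_*$, then
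$Q^+(f,f)\ge c\epsilon^2$ a.e.\ on $B_1$.
\end{lemma}

\begin{proof}
(i) Apply Lemma~\ref{lem:micro} to $g=\one_\Lambda$. Since $e^P\ge c$ on
$B_R$, we have $|B_R\setminus\Lambda|\le C\Delta_R(g)^2$. The set
$\mathcal C=\{|v|^2+|v_*|^2<4R^2\}$ contains $B_R\times B_R$ and is
invariant under collisions. As $g$ takes only the values $0$ and $1$, the
collision symmetries give
\[
 \Delta_R(g)^2\le2\int_{\mathcal C\times\Sph^2}Bg'g_*'(1-gg_*)
 \le4\int_{\mathcal C\times\Sph^2}Bg'g_*'(1-g).
\]
On $\mathcal C$ one has $v\in B_{2R}$, which proves (i).

(ii) In Carleman's variables $z_1=v'-v$ and $z_2=v_*'-v$,
\[
 Q^+(f,f)(v)=4\int\frac B{|z_1+z_2|}\,f(v+z_1)f(v+z_2)\,
 \delta_0(z_1\cdot z_2)\,dz_1dz_2 ,
\]
where $\delta_0$ is the Dirac mass and $|z_1+z_2|=|v-v_*|$. Restrict to
$\frac12<|z_1|,|z_2|<1$, where $B/|z_1+z_2|\ge c$. The restricted measure
$\delta_0(z_1\cdot z_2)\,dz_1dz_2$ is finite and nonzero. Both its
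marginals have the bounded density $3\pi/(4|z|)$. If $\epsilon_*$ is
small and $v\in B_1$, then both values of $f$ are at least $\epsilon$ on
half of its mass.
\end{proof}

\begin{lemma}\label{lem:flogf}
There are $K\ge2$ and $c,C>0$ such that every $f\in\cF(A,\kappa)$
satisfies
\[
 \nu_f\ge c\av v^\gamma,\qquad
 \int_{f\ge K}\av v^\gamma f\log f\,dv\le CD_v(f).
\]
\end{lemma}

\begin{proof}
Fix $v$. For a small $c=c(\kappa)$, the set
\[
 \Lambda_v=\{v_*\in B_{1/\kappa}:f_*\ge\kappa,\ |v-v_*|\ge c\av v\}
\]
has measure at least $\kappa/2$. This proves the bound on $\nu_f$.

Put $\cos\vartheta=\sigma\cdot(v-v_*)/|v-v_*|$. Let $S_v$ be the set of
$(v_*,\sigma)$ with $v_*\in\Lambda_v$ and $|\cos\vartheta|\le\frac12$.
Its measure is at least $\pi\kappa$. For fixed $v$ and $\sigma$, the maps
$v_*\mapsto v'$ and $v_*\mapsto v_*'$ are injective where
$|\cos\vartheta|<1$. Their Jacobians are $\frac18(1\mp\cos\vartheta)$,
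which are at least $\frac1{16}$ on $S_v$. Hence
\[
 \int_{S_v}(f'+f_*')\,d\sigma dv_*\le128\pi A .
\]
By Markov's inequality, $f'+f_*'\le K_1:=256A/\kappa$ on a subset of
$S_v$ of measure at least $\pi\kappa/2$. Put
$K=\max\{2,(2K_1^2/\kappa)^2\}$. If $f(v)\ge K$, then on this subset
$ff_*\ge\kappa f\ge2\sqrt f\,f'f_*'$, and consequently
\[
 B\,(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}\ge c\av v^\gamma f\log f .
\]
The integrand of $D_v(f)$ is nonnegative, so it remains only to integrate
over this subset and then over $\{f\ge K\}$.
\end{proof}

\end{document}
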